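\documentclass[11pt,twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\cH}{\mathcal H}

\begin{document}
\noindent{\bf Syst\`emes dynamiques / Dynamical systems}

\bigskip
\begin{center}
{\Large\bf On orbits converging to a non-resonant elliptic equilibrium
of an analytic Hamiltonian system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
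We study Hamiltonians on $\rr^{2d}$ of the form
\begin{equation}\label{ham}
H(q,p)=\sum_{l=1}^d\om_l\frac{q_l^2+p_l^2}2+O(|(q,p)|^3)
\end{equation}
with rationally independent frequencies $\om_l$. The origin is then stable
for every truncation of the Birkhoff normal form. R.~Douady [D] showed that
in the $C^\infty$ category a non-resonant elliptic point can nevertheless be
Lyapunov unstable. B.~Fayad, J.-P.~Marco and D.~Sauzin [FMS] constructed
Gevrey symplectic maps of $\rr^6$ for which such a point even attracts an
orbit. In the real analytic category, Lyapunov unstable examples with $d\ge4$
are due to B.~Fayad [F]. To our knowledge, it has remained open whether
attraction is possible in that category. We prove that it is. For every
$d\geq4$ there is a real entire Hamiltonian (\ref{ham}) with a non-constant
orbit tending to the origin (Theorem \ref{th1}). The same happens for a real
analytic symplectic map in dimension six (Theorem \ref{th2}). The proof adapts
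the method by which A.~Glutsyuk [G] disproved Ramanujan's assertion on
continued fractions with an elliptic limit.
\end{abstract}

\begin{center}
{\large\bf Orbites convergeant vers un \'equilibre elliptique non r\'esonant
d'un syst\`eme hamiltonien analytique}
\end{center}

\noindent{\bf R\'esum\'e.} Un point elliptique non r\'esonant peut attirer une
orbite en classe de Gevrey [FMS], et il peut \^etre instable en classe
analytique [F]. Nous montrons qu'il peut attirer une orbite en classe
analytique.

\begin{center}{\large\bf Version fran\c caise abr\'eg\'ee}\end{center}

\noindent{\bf Th\'eor\`eme 1.1.} Pour tout $d\ge4$, il existe un hamiltonien
r\'eel entier de la forme (\ref{ham}), \`a fr\'equences rationnellement
ind\'ependantes, dont une orbite non constante tend vers l'origine.

\smallskip
\noindent{\bf Th\'eor\`eme 1.2.} Il existe un diff\'eomorphisme symplectique
local de $(\rr^6,0)$, analytique r\'eel, pour lequel l'origine est un point
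fixe elliptique non r\'esonant qui attire une autre orbite.

\section{Main results and the plan of the paper}

\subsection{Main results}

\begin{theorem}\label{th1}
For every $d\ge4$ there exist a real entire Hamiltonian of the form
(\ref{ham}), with rationally independent $\om_1,\dots,\om_d$, and a point
$X_0\ne0$ whose orbit is defined for all $t\ge0$ and tends to $0$ as
$t\to+\infty$.
\end{theorem}

\begin{theorem}\label{th2}
There exist a real analytic local symplectic diffeomorphism $S$ of
$(\rr^6,0)$ and a point $X_0\neq0$ such that $S^n(X_0)\to0$ as $n\to+\infty$.
The eigenvalues of $DS(0)$ are $e^{\pm2\pi\ii\alpha_l}$, $l=1,2,3$, where
$1,\alpha_1,\alpha_2,\alpha_3$ are real and rationally independent.
\end{theorem}

Lyapunov instability only requires that orbits starting arbitrarily close to
$0$ leave a fixed neighbourhood. After time reversal, Theorem \ref{th1} gives
a single orbit issuing from $0$, under the same condition $d\ge4$ as in [F].
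Theorem \ref{th2} is the analytic counterpart of [FMS], in the same dimension.
For the surrounding questions see [FK], and for resonant elliptic points see
[KMV].\footnote{The author also recalls a recent preprint of B.~Fayad,
J.~Paradela, M.~Saprykina and T.~M.~Seara on attracted orbits, in which, as he
remembers it, the Hamiltonians are analytic only away from the equilibrium. He
has not verified its statement, and nothing from it is used here.}
Our frequencies are produced by the construction. We make no claim about
prescribed or Diophantine frequencies, or about lower dimensions.

\subsection{The plan of the proofs}

In [G], an elliptic M\"obius map with rational rotation number is given an
arbitrarily small perturbation that makes a whole period contracting. One
lets the contraction act for a long time, passes to a nearby rational number,
and repeats. The limit is an irrational rotation, and yet the compositions
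converge. We follow this scheme, with a ratio $\rho$ of two frequencies in the
role of the rotation number.

The new difficulty is torsion. Once an old resonance is broken, its term makes
the frequencies depend on the actions, and this effect is in general much
stronger than any new term we may add. We avoid it by keeping the orbit near
one of two invariant subspaces on which the flow is exactly linear.

It suffices to treat $d=4$. Put $w_l=p_l+\ii q_l=\sqrt{2I_l}\,e^{\ii\theta_l}$,
so that Hamilton's equations are $\dot\theta=\partial_IH$,
$\dot I=-\partial_\theta H$. All our frequency vectors have the form
$$\om=(\om_1,\om_2,1,-\rho),\qquad\rho>0.$$
Throughout the paper $\{i,j\}=\{1,2\}$.

\begin{definition}
An {\it $i$-vector} is a vector $k\in\zz^4$ with $k_i=14$, $k_j=0$ and
$k_3,k_4>0$. Its {\it slow} and {\it fast amplitudes} are
\begin{equation}\label{amp}
a^{\rm sl}_k=I_i^8I_j^5I_3^{k_3/2}I_4^{k_4/2},\qquad
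a^{\rm fa}_k=I_i^7I_j^9I_3^{k_3/2}I_4^{k_4/2}.
\end{equation}
A (slow or fast) {\it term} is a function $c\,a\sin(k\cdot\theta-\gamma)$,
where $c>0$, $\gamma\in\rr$ and $a$ is one of these amplitudes. Its {\it order}
in $I_l$ is the exponent of $I_l$ in $a$. It is {\it resonant} if
$k\cdot\om=0$. A Hamiltonian is {\it admissible} if it is $\om\cdot I$ plus a
finite ordered sum of terms.
\end{definition}

A term is the product of a monomial in $I_1,I_2$ and a constant multiple of
$\operatorname{Im}(e^{-\ii\gamma}w^k)$. Thus it is a real polynomial in $(q,p)$
that vanishes at the origin to order greater than two.

\begin{definition}
Let $H$ be admissible, and let its last term be resonant, with $i$-vector $k$
and phase $\gamma$. Let $X(t)$, $t\ge0$, be an orbit on the level $H=0$ with
$I_i(t)>0$ for large $t$. We call $(H,X)$ a {\it descending pair} if, as
$t\to\infty$,
$$I(t)\to I^*,\qquad I_i^*=0,\quad I_j^*,I_3^*,I_4^*>0,\qquad
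k\cdot\theta(t)-\gamma\to0\pmod{2\pi}.$$
A descending pair $(H',X')$ is an {\it $\eps$-continuation} of $(H,X)$ if
$$|X'(0)-X(0)|<\eps,\qquad
I'_l(t)\le I_l(t)+\eps\quad\text{for all }t\ge0\text{ and all }l.$$
\end{definition}

All terms vanish where $I_i=0$, so a descending pair has $\om\cdot I^*=0$.

\begin{example}\label{ex}
Let $\om=(1,1,1,-1)$, $k=(14,0,2,16)$ and
$H=\om\cdot I+a_k^{\rm sl}\sin(k\cdot\theta)$. The set $k\cdot\theta=0$ is
invariant, and on it $\dot I=-a_k^{\rm sl}k$. This gives a descending pair with
$I^*=(0,\frac74,\frac12,\frac94)$.
\end{example}

The first lemma allows us to move the frequencies, and to replace a slow
descent by a fast one.

\begin{lemma}\label{lemA}
Let $(H,X)$ be a descending pair whose last term has $i$-vector $k$ and order
$s\in\{7,8\}$ in $I_i$. Suppose that every other term of order at most $s$ in
$I_i$ is non-resonant. Let $\eps>0$. In each of the following cases there is
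an $\eps$-continuation $(H',X')$ with $|I'^*-I^*|<\eps$.

{\rm(a)} $H'=H+(\om'-\om)\cdot I$, where $\om'$ is any frequency vector close
enough to $\om$ with $k\cdot\om'=0$.

{\rm(b)} $s=8$ and $H'=H+\zeta a_{k'}^{\rm fa}\sin(k'\cdot\theta-\gamma')$. Here
$k'$ is a given $i$-vector with $k'\cdot\om=0$, the number $\zeta>0$ is any
small enough one, and $\gamma'$ is suitably chosen.
\end{lemma}

The second lemma stops the descent of $I_i$ and starts that of $I_j$. It also
lowers $I_3$ and $I_4$ by an amount that does not shrink with the perturbation.

\begin{lemma}[Main Technical Lemma]\label{lemB}
Let $(H,X)$ be a descending pair whose last term is fast, with an $i$-vector,
and whose other terms are non-resonant. Let $r$ be a $j$-vector with
$r\cdot\om=0$. Suppose that the third and fourth components of
\begin{equation}\label{end}
I^{**}=I^*-\tfrac1{14}I_j^*\,r
\end{equation}
are positive. Then for every $\eps>0$ and every small enough $\zeta>0$ there is
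a $\gamma'$ such that $H'=H+\zeta a_r^{\rm sl}\sin(r\cdot\theta-\gamma')$ has an
orbit $X'$ for which $(H',X')$ is an $\eps$-continuation of $(H,X)$ and
$|I'^*-I^{**}|<\eps$.
\end{lemma}

Here is the reason for the exponents in (\ref{amp}). Under a fast term $I_i$
decays like $t^{-1/6}$. The new slow term contains the factor $I_i^5$, which is
not integrable in time. So, however small $\zeta$ is, it eventually drives
$I_j$ to zero, like $t^{-1/7}$. The fast term contains the factor $I_j^9$,
which is then integrable, and $I_i$ stops at a positive value. The torsion has
order $2\cdot5-1=9$ in both actions and is negligible throughout.

The lemmas are proved in Section 2. The theorems are deduced in Section 3.

\section{Resonant frequencies. Proof of Lemmas \ref{lemA} and \ref{lemB}}

Write $z=I_i$ and $x=I_j$. We work in regions where $z>0$ is small, $x>0$ is
bounded, and $(I_3,I_4)$ lies in a compact subset of the open positive
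quadrant. There we use $(\log I,\theta)$ as coordinates. When we write
$R=O(g)$ for a Hamiltonian or a change of variables, the same bound is
understood for the derivatives of order at most two in these coordinates.

\subsection{Removal of the non-resonant terms}

\begin{proposition}\label{avg}
Let $H=\om\cdot I+U+V$, where $U$ and $V$ are sums of terms and the terms of
$V$ are non-resonant. In a region as above there is a symplectic change of
variables $\Phi=\mathrm{Id}+O(z^4x^4)$, depending only on $\om$ and $V$, such
that
$$H\circ\Phi=\om\cdot I+U+R,\qquad R=O(z^9x^9).$$
The maps $\Phi$ and $R$ depend continuously on the data. The estimates are
uniform for $\om$ near a given value, for all phases in $U$, and for bounded
coefficients in $U$.
\end{proposition}

\begin{proof}
For $V=\sum c\,a\sin(k\cdot\theta-\gamma)$ put
$\chi=-\sum c\,a\cos(k\cdot\theta-\gamma)/(k\cdot\om)$. With
$\{g,\chi\}=\partial_\theta g\cdot\partial_I\chi-\partial_Ig\cdot\partial_\theta\chi$
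we have $\{\om\cdot I,\chi\}=-V$. Every term has order at least $5$ in both $z$
and $x$. So in the coordinates $(\log I,\theta)$ the Hamiltonian field of
$\chi$ is $O(z^4x^4)$ with all its derivatives. Its flow $\Phi^\tau$ is
therefore defined for $|\tau|\le1$ and small $z$, and equals
$\mathrm{Id}+O(z^4x^4)$. Put $\Phi=\Phi^1$. Differentiating
$(\om\cdot I+U+\tau V)\circ\Phi^\tau$ in $\tau$, we get
$$R=\int_0^1\{U+\tau V,\chi\}\circ\Phi^\tau\,d\tau .$$
The bracket is a finite sum of monomials in $I$, each of order at least $9$ in
both $z$ and $x$, multiplied by trigonometric polynomials in $\theta$. This
gives the estimate of $R$. Continuity and uniformity follow from the formulas.
\end{proof}

Since $\Phi$ tends to the identity as $zx\to0$, the limits in the definition of
a descending pair may be checked in either system of variables. We shall also
use the following observation.

\begin{remark}\label{ang}
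Suppose that $|u(t)|\le\frac12$ for all large $t$ and
$\dot u=\kappa(t)(g(t)\sin u+o(1))$, where $\kappa>0$,
$\int^\infty\kappa\,dt=\infty$ and $\inf g>0$. Then $u\to0$. Indeed, if
$|u|\ge\delta>0$ at a sufficiently late time, then from that time on $|u|$ grows
at a rate at least a constant times $\kappa$, and so exceeds $\frac12$.
\end{remark}

\subsection{Local uniqueness of the descending orbit}

Let $(H,X)$ satisfy the hypothesis of Lemma \ref{lemA}. This includes the
situation of Lemma \ref{lemB}. Write the last term as $A\sin\ph$, where
$\ph=k\cdot\theta-\gamma$ and $A$ includes the coefficient. Apply Proposition
\ref{avg} with $V$ the sum of some non-resonant terms, including all terms other
than the last that have order at most $s$ in $z$. For $(x,I_3,I_4)$ in a small
box around $(I_j^*,I_3^*,I_4^*)$ we obtain
\begin{equation}\label{nf}
\cH=H\circ\Phi=\om\cdot I+A\sin\ph+R,\qquad A\asymp z^s,\quad R=O(z^{s+1}).
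\end{equation}
For a large time $t_0$, let $Y_0=\Phi^{-1}(X(t_0))$, and let $z_0$ be the
$z$-coordinate of $Y_0$. Thus $z_0\to0$ as $t_0\to\infty$. We lift the angles to
$\rr$ so that $\ph$ tends to $0$ along the orbit of $Y_0$.

Given $f>0$, let $\Gamma$ be the set of points near $Y_0$ that differ from it
only in $\theta_i$ and $I_3$ and satisfy $|\ph|\le f$ and $\cH=0$. We have
$\partial\cH/\partial I_3=1+O(z^7)$ and $\partial\cH/\partial\theta_i=O(z^7)$.
Hence $\Gamma$ is an arc parametrized by $\ph\in[-f,f]$, and
$dI_3/d\ph=O(z_0^7)$ along it.

\begin{proposition}\label{uniq}
There is an $f\in(0,\frac14]$ such that, for all large $t_0$, the point $Y_0$ is
the only point of $\Gamma$ whose forward orbit under $\cH$ satisfies
$|\ph|\le f$ at all times.
\end{proposition}

\begin{proof}
The point $Y_0$ has this property for large $t_0$. Along any orbit starting on
$\Gamma$, as long as $|\ph|\le f$, we have $-\dot z\asymp A$, and the other
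actions have derivatives $O(A)$. They therefore vary by $O(z_0)$ and stay in the
box. If $|\ph|\le f$ at all times, then $z\to0$, and $\lambda=A/z$ satisfies
$\int^\infty\lambda\,dt=\infty$.

Use the coordinates $\ph$, $\ell=\log\lambda$ and
$\eta=(\log I_l,\theta_l)_{l\ne i}$. They are obtained from $(\log I,\theta)$ by
an invertible affine map. The equations are
\begin{gather*}
\dot\ph=e^\ell\bigl(14s\sin\ph+O(z)\bigr),\qquad
\dot\ell=e^\ell\bigl(-14(s-1)\cos\ph+O(z)\bigr),\\
\dot\eta=\mathrm{const}+e^\ell O(z),
\end{gather*}
where the bounds $O(z)$ also hold for first derivatives. The region defined by
the box and by $z\le z_0$, $|\ph|\le f$ is convex in these coordinates. In it the
Jacobian matrix of the vector field is
$$e^\ell\bigl(\operatorname{diag}(14s,-14(s-1),0,\dots,0)+O(f+z_0)\bigr).$$

Suppose that two distinct points of $\Gamma$ have the stated property. Let
$\delta=(\delta\ph,\delta\ell,\delta\eta)$ be the difference of their orbits, and
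let $\bar\lambda$ be the mean of $e^\ell$ on the segment joining them. Then
$\Delta=\delta\ph^2-\delta\ell^2-|\delta\eta|^2$ satisfies
$$\dot\Delta=2\bar\lambda\bigl(14s\,\delta\ph^2+14(s-1)\delta\ell^2
+O(f+z_0)|\delta|^2\bigr).$$
Initially $\Delta>0$, by the estimate of $dI_3/d\ph$. While $\Delta>0$ we have
$|\delta|^2\le2\delta\ph^2$, so $\dot\Delta\ge\bar\lambda\Delta$ if $f$ and $z_0$
are small. We also have $|\delta\ell|\le2f$, so $\bar\lambda$ is comparable to the
value of $\lambda$ on either orbit. Thus $\Delta\to\infty$, which contradicts
$\Delta\le4f^2$.
\end{proof}

We fix this $f$ for the rest of the section.

\subsection{Proof of Lemma \ref{lemA}}

We treat both cases together. In case (a) put $B=0$ and $\psi=\ph$. In case (b)
put $\om'=\om$, $B=\zeta a_{k'}^{\rm fa}$ and $\psi=k'\cdot\theta-\gamma'$, and
choose $\gamma'$ so that $\psi=\ph$ at $Y_0$. Let $V$ consist of the terms of $H$,
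other than the last, of order at most $s$ in $z$. Proposition \ref{avg} gives
$$\cH'=H'\circ\Phi'=\om'\cdot I+A\sin\ph+B\sin\psi+O(z^{s+1}),$$
uniformly for $\om'$ near $\om$ and $\zeta\le1$. Put $\lambda=(A+B)/z$. Then
\begin{align}
\dot z&=-14(A\cos\ph+B\cos\psi)+O(z^2\lambda),\qquad
\dot I_l=O(z\lambda)\quad(l\ne i),\label{a1}\\
\dot\ph&=\frac{14}z(sA\sin\ph+7B\sin\psi)+O(z\lambda),\qquad
\dot\ph-\dot\psi=O(z\lambda).\label{a2}
\end{align}
The last equation holds because $k-k'$ has zero $i$-th component and is
orthogonal to $\om'$.

Fix a large $t_0$. Define the arc $\Gamma'$ in the same way as $\Gamma$, with
$\cH'$ in place of $\cH$. It tends to $\Gamma$ as $(\om',\zeta)\to(\om,0)$, and
$\psi=\ph$ on it. Start an orbit on $\Gamma'$ at time $t_0$. As long as
$|\ph|,|\psi|\le\frac12$, equation (\ref{a1}) gives $-\dot z\ge z\lambda$, so
$\int z\lambda\,dt\le z_0$. The other three actions and $\ph-\psi$ therefore vary
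by $O(z_0)$. Consequently, as long as $|\ph|\le f$, the orbit stays in the box
and $|\ph-\psi|\le f/2$.

By (\ref{a2}) we then have $\pm\dot\ph>0$ whenever $\ph=\pm f$, provided $z_0$ is
small. The points of $\Gamma'$ whose orbits leave through $\ph=f$, and those whose
orbits leave through $\ph=-f$, form two disjoint relatively open sets. Each
contains an endpoint. By connectedness, some $Y'\in\Gamma'$ has an orbit with
$|\ph|\le f$ for all $t\ge t_0$.

On this orbit $z\to0$, $\int^\infty\lambda\,dt=\infty$, and the other actions
converge. In case (a), Remark \ref{ang} gives $\ph\to0$. In case (b) we have
$A/B\to0$, so $\dot\psi=\lambda(98\sin\psi+o(1))$ and $\psi\to0$. Let $X'$ be the
orbit of $H'$ with $X'(t_0)=\Phi'(Y')$. For $t\ge t_0$ the actions of both $X$ and
$X'$ are within $\eps/2$ of $I^*$, if we first take $t_0$ large and then take
$(\om',\zeta)$ close to $(\om,0)$.

It remains to treat the interval $[0,t_0]$. Keep $t_0$ fixed and let
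$(\om',\zeta)\to(\om,0)$. Any limit point of the points $Y'$ lies on $\Gamma$, and
its orbit under $\cH$ satisfies $|\ph|\le f$ at all later times. By Proposition
\ref{uniq} it equals $Y_0$. Thus $X'(t_0)\to X(t_0)$. Hence $X'$ extends back to
$[0,t_0]$ and tends to $X$ uniformly there. Lemma \ref{lemA} is proved.

\subsection{Proof of Lemma \ref{lemB}}

Put $x^*=I_j^*$, $B=\zeta a_r^{\rm sl}$ and $\psi=r\cdot\theta-\gamma'$. We work in
the region where $z$ is small, $x\le2x^*$, and $(I_3,I_4)$ lies in a fixed small
neighbourhood of the segment from $(I_3^*,I_4^*)$ to $(I_3^{**},I_4^{**})$. Apply
Proposition \ref{avg} with $V$ the sum of all terms of $H$ except the last. It
gives
$$\cH'=H'\circ\Phi=\om\cdot I+A\sin\ph+B\sin\psi+R,$$
$$A\asymp z^7x^9,\qquad B\asymp\zeta z^5x^8,\qquad R=O(z^9x^9)=O(z^2A).$$
Below, $C$ and the implied constants are independent of $\zeta\le1$, of
$\gamma'$, of the large time $t_0$, and of the numbers $K_0,K$ chosen later.
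Define
$$\mu=\frac Az,\qquad\nu=\frac Bx,\qquad
L=(I_3,I_4)-\frac z{14}(k_3,k_4)-\frac x{14}(r_3,r_4).$$
Since $k\cdot\om=r\cdot\om=0$, Hamilton's equations give
\begin{gather}
\dot z=-14A\cos\ph+O(z^2A),\quad
\dot x=-14B\cos\psi+O(z^2A),\quad\dot L=O(z^2A),\label{b1}\\
\dot\ph=\mu'\sin\ph+O(B|\psi|/z)+O(z^2\mu),\label{b2}\\
\dot\psi=\nu'\sin\psi+O\bigl((|\ph|+z^2)A/x\bigr).\label{b3}
\end{gather}
Here $\mu'=k\cdot\partial_IA\ge98\mu$ and $\nu'=r\cdot\partial_IB\ge112\nu$, because
all components of $k$ and $r$, and all exponents, are non-negative.

\medskip\noindent{\bf Estimates of the actions.}
Consider an orbit that starts at time $t_0$ with $z=z_0$ and with actions within
$O(z_0)$ of those of $Y_0$. Follow it as long as $|\ph|,|\psi|\le\frac12$. By
(\ref{b1}),
\begin{equation}\label{b4}
7A\le-\dot z\le CA,\qquad-\dot x\ge7B-Cz^3\mu,\qquad\int z^2A\,dt\le z_0^3 .
\end{equation}
So $z$ decreases, and
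\begin{equation}\label{b5}
x\le x^*+o(1),\qquad L=(I_3^{**},I_4^{**})+o(1),
\end{equation}
where $o(1)$ refers to $t_0\to\infty$. In particular the orbit stays in our
region. The actions $z$ and $x$ do not vanish in finite time, since their
logarithms have bounded derivatives.

While $x\ge x^*/2$, we have $B\le C\zeta z^5\le C\zeta\frac d{dt}z^{-1}$.
Integrating (\ref{b1}), we obtain $x(t_0)-x(t)\le C\zeta/z(t)+Cz_0^3$. Hence, if
$x$ reaches $x^*/2$ for the first time at $t_1$, then
\begin{equation}\label{b6}
z(t)\le C\zeta\qquad\text{for }t\ge t_1 .
\end{equation}
Before $t_1$ we have $\mu/x\le C\mu$. After $t_1$ we have
$\mu/x\asymp z^6x^8\le C\zeta z^5x^8\le C\nu$. So at all times
\begin{equation}\label{b7}
A/x\le Cz(\mu+\nu).
\end{equation}

\medskip\noindent{\bf Choice of the orbit and of the phase.}
Put
$$F=fe^{K(x-2x^*)},\qquad G=K_0zF,$$
and consider the block $|\ph|\le F$, $|\psi|\le G$. We choose $K_0$ large, then
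$K$ large, and then $t_0$ large. The last choice ensures that $G\le\frac12$ and
that $z_0^2/F$ and $Kz_0^3$ are as small as we need. Note that
$fe^{-2Kx^*}\le F\le f$.

On the faces $|\ph|=F$, formulas (\ref{b2}) and (\ref{b4}) give
$$\frac d{dt}(|\ph|-F)\ge49\mu F-CK_0BF-Cz^2\mu+KF(7B-Cz^3\mu).$$
This is positive if $7K>CK_0$ and $z_0$ is small. On the faces $|\psi|=G$ we have
$-\dot G=G(-\dot z/z-K\dot x)\ge6\mu G$. So (\ref{b3}) and (\ref{b7}) give
$$\frac d{dt}(|\psi|-G)\ge(56\nu+6\mu)G-CzF(\mu+\nu)\ge(6K_0-C)\,zF(\mu+\nu).$$
This is positive if $6K_0>C$. Thus an orbit of the kind considered that reaches
the boundary of the block crosses it outwards, transversally to every face that
it meets.

Now let $(u,v)\in[-1,1]^2$. Starting from $Y_0$, change $\theta_i$ so that
$\ph=uF$. Choose $\gamma'$ so that $\psi=vG$. Finally change $I_3$, by $O(z_0^5)$,
so that $\cH'=0$; this does not affect $\ph$, $\psi$, $F$ or $G$. We obtain a
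Hamiltonian and an initial point that depend continuously on $(u,v)$.

Suppose that each of these orbits leaves the block. By transversality the exit
time is continuous in $(u,v)$, and it equals $t_0$ on the boundary of the square.
The value of $(\ph/F,\psi/G)$ at the exit time then defines a retraction of the
square onto its boundary, which is impossible. So for some $(u,v)$ the orbit stays
in the block for all $t\ge t_0$. Fix the corresponding phase $\gamma'$ and initial
point $Y'$.

\medskip\noindent{\bf The limit of the orbit.}
Suppose that $x>x^*/2$ for all $t\ge t_0$. Then $-\dot z\asymp z^7$ and $z\to0$.
Also $B\asymp\zeta|\dot z|/z^2$, so $\int^\infty B\,dt=\infty$. By (\ref{b4}) this
would force $x\to-\infty$. Hence the time $t_1$ exists.

For $t\ge t_1$, estimate (\ref{b6}) gives $z^2A/B=O(\zeta^3)$. So for small $\zeta$
$$-\dot x\asymp B\asymp\zeta z^5x^8,\qquad
\frac d{dt}\,\frac1z\asymp z^5x^9\le\frac C\zeta\,|\dot x|.$$
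Therefore $1/z$ is bounded, and $z$ tends to a limit in $(0,z_0]$. It follows that
$x\to0$ and $\int^\infty x^7dt=\infty$. By (\ref{b1}) and (\ref{b4}), $L$
converges. Finally, for our fixed $\zeta$, equation (\ref{b3}) reads
$\dot\psi=\nu'\sin\psi+O(x^8)$ with $\nu'\asymp x^7$. So $\psi\to0$ by Remark
\ref{ang}.

Let $X'$ be the orbit of $H'$ with $X'(t_0)=\Phi(Y')$. If $t_0$ was chosen large
enough, then (\ref{b5}) shows that $|I'^*-I^{**}|<\eps$, and that
$I'_l(t)\le I^*_l+\eps/2\le I_l(t)+\eps$ for $t\ge t_0$.

Keep $t_0$ fixed and let $\zeta\to0$. Then $\cH'\to\cH$, uniformly in $\gamma'$.
Every limit point of the points $Y'$ lies on $\Gamma$ and has a forward orbit with
$|\ph|\le f$. By Proposition \ref{uniq}, $Y'\to Y_0$. As before, $X'$ extends back
to $[0,t_0]$ and tends to $X$ uniformly there. Lemma \ref{lemB} is proved.

\section{The non-resonant limit. Proof of Theorems \ref{th1} and \ref{th2}}

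\subsection{The induction}

For an $i$-vector $k$ and a $j$-vector $r$, let $\Lambda(k,r)$ be the set of
frequency vectors orthogonal to both. It is parametrized by $\rho$:
$$\om_i=\frac{\rho k_4-k_3}{14},\qquad\om_j=\frac{\rho r_4-r_3}{14}.$$
If $\rho=P/Q$ with positive integers $P,Q$, then $(0,0,P,Q)\cdot\om=0$. So adding
a multiple of $(0,0,P,Q)$ to a resonant vector gives another resonant vector.

\begin{definition}
A {\it configuration of rank $m$} consists of a descending pair $(H,X)$, whose last
term is slow with an $i$-vector $k$, and a $j$-vector $r$ with $r\cdot\om=0$. We
require the following two conditions.

(i) All terms except the last two are non-resonant. The last but one, if there is
one, is fast, and its vector is the $j$-vector $r-N(0,0,P,Q)$, where $N\ge1$ and
$\rho=P/Q$.

(ii) With $I^{**}$ defined by (\ref{end}),
$$|2^mI_3^*-1|<\tfrac1{10},\qquad|2^{m+1}I_3^{**}-1|<\tfrac1{10}.$$
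\end{definition}

The vector $r$ is kept in reserve: no term with this vector has been added yet.
Example \ref{ex}, with $r=(0,14,2,16)$, is a configuration of rank $1$. We pass from
rank $m$ to rank $m+1$ in four steps. Each step replaces the pair by an
$\eps$-continuation, with $\eps$ as small as we please. In the first three steps we
take $\eps$ so small that the open condition (ii) persists.

\medskip\noindent{\bf Step 1.}
The last but one term, if present, has order $9$ in $I_i$, so Lemma \ref{lemA}(a)
applies. Move $\om$ along $\Lambda(k,r)$ to a nearby point with a different
rational value of $\rho$. By (i), the last but one term becomes non-resonant. The
earlier terms remain so if the move is small.

\medskip\noindent{\bf Step 2.}
Write the present value of $\rho$ as $P_1/Q_1$, and put $k'=k+(0,0,P_1,Q_1)$. By
Lemma \ref{lemA}(b), add a fast term with vector $k'$.

\medskip\noindent{\bf Step 3.}
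The last term now has order $7$ in $I_i$, and the only other resonant term has order
$8$. So Lemma \ref{lemA}(a) applies again. Move $\om$ along $\Lambda(k',r)$ to a
nearby point with rational $\rho=P_2/Q_2\ne P_1/Q_1$. There
$k\cdot\om=\rho Q_1-P_1\ne0$. So, if the move is small, all terms except the last
are non-resonant.

\medskip\noindent{\bf Step 4.}
We have $\om\cdot I^{**}=0$ and $I_1^{**}=I_2^{**}=0$. Hence
$\rho I_4^{**}=I_3^{**}>0$, and Lemma \ref{lemB} applies. Add a slow term with vector
$r$. The new limit actions $I'^*$ are within $\eps$ of $I^{**}$, and
$0<I_i'^*<\eps$. For small $\eps$, the first inequality of (ii) holds with $m+1$ in
place of $m$. As the new reserve vector take
$$r^+=k'+N(0,0,P_2,Q_2),\qquad N\ge1.$$
The quantity in the second inequality of (ii) becomes
$$I_3'^*-\tfrac1{14}I_i'^*\,(k_3'+NP_2).$$
As $N$ increases, it decreases from a value close to $I_3'^*$ in equal positive steps
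of size less than $\eps P_2$. Since $k'$ and $P_2$ were fixed before $\eps$, we can
choose $N$ so that it differs from $2^{-m-2}$ by less than $2^{-m-2}/10$. Condition
(i) holds by construction. We have obtained a configuration of rank $m+1$, with $i$
and $j$ interchanged.

\subsection{Proof of Theorem \ref{th1}}

Number all the steps consecutively by $n=1,2,\dots$. Let $(H_n,X_n)$ be the pair
after step $n$, and let $(H_0,X_0(\cdot))$ be that of Example \ref{ex}. At step $n$,
made while passing from rank $m$ to rank $m+1$, we impose the following further
conditions.

\begin{enumerate}
\item[(A)] The step is an $\eps_n$-continuation with $\eps_n\le2^{-n-1}|X_0(0)|$.
\item[(B)] An added term has modulus at most $2^{-n}$ on the complex ball of radius
$n$. A change of frequencies satisfies $|\om'-\om|\le2^{-n-2}$.
\item[(C)] When the frequencies are changed, every $h\in\zz^4$ with $|h|\le m$
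satisfies $|h\cdot\om'|\ge(1-2^{-n})|h\cdot\om|$. Moreover $h\cdot\om'\ne0$, unless
$h\cdot\om$ vanishes identically on the line along which we move.
\end{enumerate}

These conditions only require small enough perturbations and exclude finitely many
values of $\rho$, so they can be met. By (B), $H_n$ converges uniformly on compact
subsets of $\mathbb C^8$ to a real entire function $H$ of the form (\ref{ham}). All
the frequency vectors stay within $\frac14$ of $(1,1,1,-1)$.

\medskip\noindent{\bf The limit frequencies are rationally independent.}
Let $h\in\zz^4\setminus\{0\}$ and $m\ge|h|$. The function $h\cdot\om$ vanishes
identically on $\Lambda(k,r)$ exactly when $h$ lies in the real span of $k$ and $r$.
The vectors $k,k',r$ are linearly independent. So if $h\cdot\om$ vanishes identically
on the lines of both Step 1 and Step 3, then $h$ is a multiple of $r$. If the same
happens at the next rank, then $h$ is also a multiple of $r^+$. This is impossible,
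since $r$ is a $j$-vector and $r^+$ is an $i$-vector. Hence, by (C),
$h\cdot\om\ne0$ after one of these four steps. Since $\prod_n(1-2^{-n})>0$, condition
(C) shows that $h\cdot\om\ne0$ in the limit as well.

\medskip\noindent{\bf The limit orbit tends to the origin.}
By (A), the points $X_n(0)$ converge to a nonzero point. The orbits $X_n(t)$, $t\ge0$,
are uniformly bounded, by the definition of an $\eps$-continuation. They therefore
converge, uniformly on bounded time intervals, to an orbit $X$ of $H$ defined for all
$t\ge0$. For every $n$ its actions satisfy
\begin{equation}\label{fin}
I_l(X(t))\le I_l(X_n(t))+\sum_{n'>n}\eps_{n'}\qquad(t\ge0,\ l=1,\dots,4).
\end{equation}
In the configuration of rank $m$, condition (ii) gives $I_3^*\le2^{1-m}$. It also gives
$I_3^{**}>0$, whence $I_j^*\le14I_3^*$. Finally $I_i^*=0$ and
$\rho I_4^*=I_3^*+\om_jI_j^*$. Thus $|I^*|\le C2^{-m}$ with an absolute constant $C$.
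In (\ref{fin}) take $n=4(m-1)$, let $t\to\infty$, and then let $m\to\infty$. We obtain
$X(t)\to0$.

This proves Theorem \ref{th1} for $d=4$. For $d>4$, add $\sum_{l>4}\om_lI_l$, with
frequencies chosen so that all $d$ of them are rationally independent, and take
$w_l=0$ for $l>4$ on the orbit.

\subsection{Proof of Theorem \ref{th2}}

Delete the factor $I_4^{k_4/2}$ from both amplitudes (\ref{amp}), and take
$\rr^6\times(\rr/2\pi\zz)\times\rr$ as the phase space, with coordinates
$(w_1,w_2,w_3,\theta_4,I_4)$. The proofs in Section 2 used only that the exponent of
$I_4$ is non-negative. So both lemmas, Example \ref{ex} and the induction remain
valid. In (A), replace $|X_0(0)|$ by the norm of its $\rr^6$-component. In (B), use
the complex ball of radius $n$ in $\mathbb C^6$ multiplied by the strip
$|\operatorname{Im}\theta_4|\le n$. The action $I_4$ stays bounded along the orbits
because they have zero energy. We obtain a real entire Hamiltonian
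$$\om_1I_1+\om_2I_2+I_3-\rho I_4+W(w_1,w_2,w_3,\theta_4),\qquad W=O(|w|^3),$$
with $\om_1,\om_2,1,\rho$ rationally independent. It has an orbit on which
$w=(w_1,w_2,w_3)$ is nonzero and tends to $0$.

Now $\dot\theta_4=-\rho$, so $w$ obeys a Hamiltonian system on $\rr^6$ that is periodic
in time, with period $2\pi/\rho$. Its period map $S$, taken at $\theta_4=0$, is a real
analytic symplectic diffeomorphism near $0$. The linear part of $S$ has rotation
numbers $(\alpha_1,\alpha_2,\alpha_3)=(\om_1,\om_2,1)/\rho$, and these are rationally
independent together with $1$. The values of $w$ at the sufficiently late times with
$\theta_4\in2\pi\zz$ form a nonzero orbit of $S$ that tends to $0$. Theorem \ref{th2}
is proved.

\section{Acknowledgements}

The scheme of creating attraction at successive rational parameters is taken from [G].
Passing to a limit through rational frequencies goes back to D.~Anosov and A.~Katok
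[AK], and following a chain of invariant tori goes back to V.~Arnold [A]. Resonant
monomials of increasing degree, combined with an action that serves as a parameter,
appear in Fayad's examples [F]. The retraction argument is Wa\.zewski's [W], and
Propositions \ref{avg} and \ref{uniq} use the standard averaging and cone arguments.

\section{Bibliography}

\noindent[A] V.~I.~Arnold, Instability of dynamical systems with several degrees of
freedom. Soviet Math. Dokl. 5 (1964), 581--585.

\smallskip\noindent[AK] D.~V.~Anosov, A.~B.~Katok, New examples in smooth ergodic
theory. Ergodic diffeomorphisms. Trans. Moscow Math. Soc. 23 (1970), 1--35.

\smallskip\noindent[D] R.~Douady, Stabilit\'e ou instabilit\'e des points fixes
elliptiques. Ann. Sci. \'Ecole Norm. Sup. (4) 21 (1988), 1--46.

\smallskip\noindent[F] B.~Fayad, Lyapunov unstable elliptic equilibria. J. Amer. Math.
Soc. 36 (2023), 81--106.

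\smallskip\noindent[FK] B.~Fayad, R.~Krikorian, Some questions around quasi-periodic
dynamics. Proceedings of the International Congress of Mathematicians, Rio de Janeiro,
2018.

\smallskip\noindent[FMS] B.~Fayad, J.-P.~Marco, D.~Sauzin, Attracted by an elliptic
fixed point. Ast\'erisque 416 (2020), 321--340.

\smallskip\noindent[G] A.~A.~Glutsyuk, On convergence of generalized continued
fractions and Ramanujan's conjecture. C. R. Math. Acad. Sci. Paris 341 (2005),
427--432.

\smallskip\noindent[KMV] V.~Kaloshin, J.~N.~Mather, E.~Valdinoci, Instability of
resonant totally elliptic points of symplectic maps in dimension 4. Ast\'erisque 297
(2004), 79--116.

\smallskip\noindent[W] T.~Wa\.zewski, Sur un principe topologique de l'examen de
l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires.
Ann. Soc. Polon. Math. 20 (1947), 279--313.

\end{document}
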